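\documentclass[11pt]{amsart}
\usepackage[a4paper,text={14.5cm,23cm},centering]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\p}{\mathbb P}
\newcommand{\F}{\mathbb F}
\newcommand{\kk}{\mathbf k}
\newcommand{\bk}{\bar{\mathbf k}}
\newcommand{\OO}{\mathcal O}
\newcommand{\TT}{\mathcal T}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\ord}{ord}

\title{Counting Cremona transformations over a finite field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\section{Introduction}

Let $\Bir_\kk(\p^n)$ be the group of birational self-maps of $\p^n$ over a field $\kk$. If $n=2$ and $\kk$ is algebraically closed, it is generated by linear maps and de Jonqui\`eres maps. Over a finite field this fails \cite{LZ}. For $\kk=\F_2$, Schneider \cite{Sch} gave a generating set made of finitely many maps and three infinite families, each attached to a pencil of lines or conics. For $n\geq3$ no comparable description is known, and linear and de Jonqui\`eres maps do not generate even over $\mathbb C$ \cite{BLZ}.

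Over $\kk=\F_q$, the set $\Bir_d$ of elements of degree $d$ is finite. So besides asking for generators, one can ask how many Cremona transformations there are and what most of them look like. We answer both questions in every dimension and over every finite field.

We use the term \emph{de Jonqui\`eres map} in its narrowest sense (compare \cite{PS}). It means a map which, up to pre- and postcomposition with $\PGL_{n+1}(\kk)$, is
\begin{equation}\label{eq:jonq}
[x_0:\dots:x_n]\mapsto[\alpha x_0+\beta:(\alpha'x_0+\beta')x_1:\dots:(\alpha'x_0+\beta')x_n].
\end{equation}
Here $\alpha,\beta,\alpha',\beta'\in\kk[x_1,\dots,x_n]$ are coprime forms of degrees $d-1,d,d-2,d-1$ with $\alpha\beta'\neq\alpha'\beta$. They have
\[
N(d)=h(d)+2h(d-1)+h(d-2)\ \text{ coefficients, where }\ h(d)=\binom{d+n-1}{n-1}.
\]

\begin{theorem}\label{thm:count}
Let $\kk=\F_q$ and $n\geq2$. As $d\to\infty$, the proportion of de Jonqui\`eres maps in $\Bir_d$ tends to $1$, and
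\[
\#\Bir_d=(1+o(1))\,\rho_n\,\frac{\#\p^n(\kk)^2\cdot\#\PGL_n(\kk)}{q-1}\,q^{N(d)},
\]
where $\rho_2=(1-q^{-3})(1-q^{-4})$ and $\rho_n=1$ for $n\geq3$. If $n\geq3$, the error $o(1)$ and the proportion of other maps are $O(q^{-\theta d^{n-2}})$ for every $\theta<2/(n-2)!$.
\end{theorem}

For example, over $\F_2$ the number of Cremona transformations of degree $d$ is asymptotic to $\frac{15435}{64}\,16^d$ on $\p^2$, and to $37800\cdot2^{2d^2+2d+1}$ on $\p^3$.

\begin{corollary}\label{cor:inv}
The proportion of elements of $\Bir_d$ that are the product of a linear map and at most two involutions tends to $1$.
\end{corollary}

The main step is the following statement. It says that, for the purpose of counting, finitely many fibrations account for the Cremona group in every dimension. Given a fibration $\pi$, write $\Bir(\p^n/\pi)$ for the group of $\gamma\in\Bir_\kk(\p^n)$ with $\pi\circ\gamma=\pi$.

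\begin{theorem}\label{thm:structure}
Let $\kk=\F_q$, $n\geq2$ and $\eps>0$. There are finitely many rational fibrations $\pi_1,\dots,\pi_s$ of $\p^n$, whose generic fibers are geometrically integral and geometrically rational curves, with the following property. For large $d$, all but $q^{\eps d^{n-1}}$ elements of $\Bir_d$ lie in a union of $q^{O(d^{n-2}\log d)}$ cosets $f\circ\Bir(\p^n/\pi_i)$.
\end{theorem}

The closest earlier results concern the complex variety of maps of degree $d$. For $n=2$, Nguyen and Bisi--Calabri--Mella showed that it has dimension $4d+6$ and that its largest component consists of de Jonqui\`eres maps, see \cite{BCM}. The growth of the number of its components is studied in \cite{CCMMM}. For $n=3$, degrees $2$ and $3$ are studied in \cite{PRV,DH}. Such geometric information describes the limit $q\to\infty$ with $d$ fixed. For fixed $q$, dimensions alone do not bound the number of points, since the number and degrees of the components grow with $d$. Our proof does not use this variety. Nor does it use resolution of singularities or the Sarkisov program. It includes a compactness argument, so the implied constants are not explicit.

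\bigskip
The proof has three parts, which follow the preliminaries of Section~\ref{sec:prel}. The inverse of a map of degree $d$ can have degree $d^{n-1}$, and in Section~\ref{sec:inverse} we reduce this to $O(d)$ at a small cost. In Sections~\ref{sec:det} and~\ref{sec:fib} we show that any large set of maps produces a fibration into curves. In Sections~\ref{sec:groups} and~\ref{sec:count} we count the maps attached to one fibration.

Two tools are borrowed. One is the determinant method of Bombieri--Pila and Heath-Brown \cite{BP,HB}, developed over $\F_q(t)$ in \cite{Sed,Ver}. We apply it over the function field of a hypersurface of general type. The other is the approximation of a linear system by its Frobenius roots \cite{BMS,HY}, an analogue of Demailly's approximation by multiplier ideals \cite{Dem}.

\section{Preliminaries}\label{sec:prel}

We fix $n\geq2$ and $\kk=\F_q$ of characteristic $p$. All constants may depend on them. We write $K=\kk(\p^n)$, $h'(e)=\binom{e+n-2}{n-2}$, and $\|B\|=\log_q\#B$ for a finite set $B$. We set $h(e)=0$ for $e<0$. Recall that $\deg f^{-1}\leq(\deg f)^{n-1}$.

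\subsection{Linear systems and covering curves}

Let $S_e$ be the space of forms of degree $e$ in $\kk[x_0,\dots,x_n]$. A \emph{linear system} is a nonzero subspace $V\subset S_e$. We write $VW$ for the span of the products, and $V_f$ for the span of the coordinates of a map $f$. If the image of $V$ has dimension $r$, then its degree is at least $\dim V-r$. We write $[V]$ for the nef class of the moving part of $V$, on any normal projective model where this part has no base point.

Fix an algebraically closed field $\Omega\supset\kk$ of infinite transcendence degree. An integral curve $C\subset\p^n_\Omega$ is \emph{covering} if it lies on no hypersurface defined over $\bk$. For such a curve, with normalization $\widetilde C$, put
\[
V\cdot C=e\deg C-\sum_{P\in\widetilde C}\ord_PV .
\]
This is the degree of $[V]$ on the strict transform of $C$. It is additive in products and increases with $V\subset S_e$. It can only drop when $C$ specializes to another covering curve.

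For $g\in\Bir_\kk(\p^n)$, let $\ell_g$ be the image under $g$ of a generic line. It is covering, and $V_f\cdot\ell_g=\deg(f\circ g)$.

Let $\Sigma(C)$ be the set of points of $\widetilde C$ that map into a $\kk$-subvariety of codimension at least $2$. If $V\subset S_e$ has no fixed component, its \emph{hull along $C$} is
\[
\widehat V=\{s\in S_e\mid \ord_Ps\geq\ord_PV\text{ for all }P\in\Sigma(C)\}.
\]
We have $V\subset\widehat V$ and $\widehat V\cdot C=V\cdot C$. There are at most $(e\deg C+1)^{\#\Sigma(C)}$ hulls of degree $e$. The set $\Sigma(\ell_g)$ is cut out on the line by the hypersurfaces contracted by $g$, so it has at most $(n+1)\deg g$ points.

\begin{lemma}\label{lem:sweep}
Let $V\subset S_e$ and let $C$ be a curve, not in its base locus, with $V\cdot C\leq b$.
\begin{enumerate}
\item If $C$ is covering, then $V$ restricts injectively to the union of $b+1$ generic hyperplanes. In particular $\dim V\leq(b+1)h(e)$.
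\item Let $X$ be an integral hypersurface over an algebraically closed field $\kk'\subset\Omega$ of finite transcendence degree. If $X$ is the smallest closed set defined over $\kk'$ that contains $C$, then $\dim V|_X\leq(b+1)\deg(X)h'(e)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $b+1$ hyperplanes whose coefficients are algebraically independent over a field of definition of $C$ and $X$. Adjoining these coefficients to the ground field does not affect the hypothesis on $C$. An element of $V$ that vanishes on the hyperplanes, respectively on their intersections with $X$, has $b+1$ zeros on $C$ outside the base locus. So it vanishes on $C$, and hence on $\p^n$, respectively on $X$.
\end{proof}

Over a small field, a bounded number of sections need not have the same base points as the whole system. The next lemma is our substitute.

\begin{lemma}\label{lem:few}
Let $W$ be a linear system defining a generically finite map. There is $A\subset W$ with $\dim A\leq n+1$ such that $W\cdot C\leq n2^{n+1}A\cdot C$ for every covering curve $C$.
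\end{lemma}

\begin{proof}
Work on a model where $W$ has no base point. We claim that for every effective $r$-cycle $Z$ over $\kk$, there are $s_0,\dots,s_r\in W$ such that $[s_0:\dots:s_r]$ has degree at least $2^{-r-1}[W]^r\cdot Z$ on $Z$. Only the components on which this map is defined and dominant are counted.

A random element of $W$ vanishes on a given component with probability at most $1/2$. So we can choose $s_r$ such that the part $Z'$ of $Z$ on which $s_r\neq0$ has at least half of the degree. This settles the case $r=0$. For $r>0$, apply induction to the divisor of $s_r$ on $Z'$, obtaining $s_0,\dots,s_{r-1}$. A component of this divisor that dominates the hyperplane $\p^{r-1}$ comes from components of $Z'$ that dominate $\p^r$. The inequality $\sum e_if_i\leq\deg$ for the valuations above this hyperplane proves the claim.

For $r=n$ we get $A$ with $2^{n+1}[A]^n\geq[W]^n\geq[A]^{n-1}[W]$. By Siu's inequality \cite[Theorem~2.2.15]{Laz}, whose proof holds over any field, $t[A]-[W]$ is big as soon as $t[A]^n>n[A]^{n-1}[W]$. A big class has nonnegative degree on covering curves.
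\end{proof}

\subsection{A rigid hypersurface}

We fix a smooth hypersurface $D\subset\p^n$ over $\kk$, of degree at least $n+2$, that does not contain $[0:\dots:0:1]$. It exists by \cite{Poo}. Since $D$ has nonzero regular forms of top degree, it is not ruled. Hence no Cremona transformation contracts it.

\begin{lemma}\label{lem:rigid}
A map $g\in\Bir_\kk(\p^n)$ is determined by $g|_D$. The number of maps with a given image $g(D)$ is bounded by a constant.
\end{lemma}

\begin{proof}
A form in $H^0(K_{\p^n}+D)$ has no pole along a divisorial valuation other than $D$. Indeed, such a valuation is reached by blowing up its successive centers. At each step the discrepancy is at least $1$, and the multiplicity of the strict transform of $D$ is at most $1$.

So the maps that send $D$ onto $D$ act on the finite vector space $H^0(K_{\p^n}+D)$. This action is faithful, as $K_{\p^n}+D$ is very ample. Taking residues along $D$ is injective, so a map that is the identity on $D$ acts trivially.
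\end{proof}

\subsection{Frobenius roots}

\begin{lemma}\label{lem:roots}
Let $V\subset S_d$ have no fixed component. There are linear systems $V_{[e]}\subset S_e$ without fixed component, for $1\leq e\leq d$, such that:
\begin{enumerate}
\item $v(V)\geq\frac de\,v(V_{[e]})$ for every valuation $v$ of $K$, and so $V\cdot C\leq\frac de\,V_{[e]}\cdot C$ for every covering curve $C$;
\item $V_{[2e]}\cdot C\leq2V_{[e]}\cdot C$ for every covering curve $C$;
\item $V_{[e]}\cdot\ell_g\leq\frac ed\,V\cdot\ell_g+(2n+3)\deg g$ for every $g\in\Bir_\kk(\p^n)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Fix $Q=p^r\geq d$ and set $m_e=\lfloor eQ/d\rfloor$. Each $G\in V^{m_e}$ is uniquely of the form $\sum x^\nu G_\nu^Q$ with $0\leq\nu_i<Q$, and the $G_\nu$ are forms of degree at most $e$. Let $\mathfrak a_e$ be the ideal generated by all the $G_\nu$, and let $V_{[e]}$ be its part of degree $e$.

The ideal $\mathfrak a_e$ is the smallest one whose Frobenius power $\mathfrak a_e^{[Q]}$ contains $V^{m_e}$. This gives (1) and the absence of fixed components. As $m_{2e}\geq2m_e$, it also gives $\mathfrak a_{2e}\subset\mathfrak a_e^2$, which implies (2).

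For (3), let $P\in\Sigma(\ell_g)$. Then $v=\ord_P$ is the valuation of a hypersurface contracted by $g$. Work in a standard affine chart containing its center, with volume form $\omega$. The order $a_P$ of $g^*\omega$ along the hypersurface is positive, and $\sum_Pa_P=(n+1)(\deg g-1)$.

The form $G_\nu\,\omega$ is obtained by applying the Cartier operator $r$ times to a monomial multiple of $G\omega$. This operator is intrinsic to $K$, is $p^{-1}$-linear, and preserves regular forms. Hence $v(G_\nu)+a_P\geq\lfloor v(G)/Q\rfloor$, and therefore
\[
\ord_PV_{[e]}\geq\Big(\frac ed-\frac1Q\Big)\ord_PV-2a_P .
\]
Summing over $P$ and using $\sum_P\ord_PV=d\deg g-V\cdot\ell_g$ gives (3).
\end{proof}

\section{Reducing the degree of the inverse}\label{sec:inverse}

\begin{lemma}\label{lem:thin}
Let $f\in\Bir_\kk(\p^n)$ with $\deg f^{-1}=d'$. Let $W\subset S_e$ define a generically finite map, and assume $W\cdot\ell_f\leq b$. Then $\dim W\leq n\,e\,b^{n-1}/d'+n$.
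\end{lemma}

\begin{proof}
The moving part $U$ of $W\circ f$ has degree at most $b$. The image under $f$ of a generic hyperplane has degree $d'$. So a nonzero element of $U^m\otimes\Omega$ vanishes on at most $me/d'$ generic hyperplanes, and $\dim W^m\leq(me/d'+1)h(mb)$. Letting $m\to\infty$ shows that the image of $W$ has degree at most $neb^{n-1}/d'$.
\end{proof}

\begin{proposition}\label{prop:balls}
For every $\eps>0$ there is $L$ such that, for large $d$, the set $\Bir_d$ is covered by at most $q^{\eps d^{n-1}}$ sets of the form
\[
\{f\in\Bir_d\mid\deg(f^{-1}\circ f_0)\leq Ld\},\qquad\text{with }\deg f_0\leq d.
\]
\end{proposition}

\begin{proof}
For $n=2$ take $f_0=\mathrm{id}$. Let $n\geq3$. We treat each of the at most $d^{n-1}$ values of $d'=\deg f^{-1}$ separately. Fix a small $\delta>0$, and let $e$ run through the powers of $2$ up to $\delta d'$.

Put $W_e(f)=S_1(V_{f^{-1}})_{[e]}$, and choose $A_e(f)\subset W_e(f)$ as in Lemma~\ref{lem:few}. Lemma~\ref{lem:roots}(3) gives $A_e(f)\cdot\ell_f\leq W_e(f)\cdot\ell_f\leq(2n+5)d$. So there is $c$, depending only on $n$, such that
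\begin{equation}\label{eq:transfer}
A_e(f)=A_e(f_0)\quad\Longrightarrow\quad W_e(f)\cdot\ell_{f_0}\leq cd .
\end{equation}

There are $O(1)$ possibilities for $A_1(f)$. Suppose that $A_e(f)$ is given, and fix one $f_0$ with this value. By \eqref{eq:transfer} and Lemma~\ref{lem:roots}(2), we have $W_{2e}(f)\cdot\ell_{f_0}\leq2cd$. There are $q^{O(d\log d)}$ possibilities for the hull of $W_{2e}(f)$ along $\ell_{f_0}$. By Lemma~\ref{lem:thin}, this hull has dimension $O(ed^{n-1}/d'+1)$, and $A_{2e}(f)$ is spanned by $n+1$ of its elements.

Summing over $e$, the number of possibilities for the last $A_e(f)$ is at most $q^{O(\delta d^{n-1}+d\log^2d)}$, with an implied constant independent of $\delta$. As $n\geq3$, this is small enough for a suitable $\delta$. If $f$ and $f_0$ have the same last $A_e$, then Lemma~\ref{lem:roots}(1) and \eqref{eq:transfer} give
\[
\deg(f^{-1}\circ f_0)=V_{f^{-1}}\cdot\ell_{f_0}\leq\tfrac{d'}e\,cd\leq2cd/\delta.\qedhere
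\]
\end{proof}

\section{The determinant method}\label{sec:det}

\begin{proposition}\label{prop:det}
For all $\eps>0$ and $a\geq1$, there is an integer $c=c(\eps,a)$ with the following property. Let $w\geq1$, and let $d$ be large in terms of $\eps,a,w$. Let $A=S_1^wV$, where $V$ is a linear system of degree at most $d^2$. Assume that $A\cdot\ell_g\leq awd$ for at least $q^{\eps d^{n-1}}$ maps $g\in\Bir_\kk(\p^n)$. Then there is a covering curve $C$ with $A\cdot C\leq cw$.
\end{proposition}

\begin{proof}
We may assume that $V$ has no fixed component. The maps $g$ have degree at most $ad$. By Lemma~\ref{lem:rigid}, the graphs $\Gamma_g\subset D\times\p^n$ of their restrictions to $D$ are distinct.

We construct integral $\kk$-subvarieties $\TT\subset D\times\p^n$ of relative dimension $r=n,n-1,\dots$ over $D$. Each has degree $d^{O(1)}$ and contains the graphs of a set $G$ of our maps with $\|G\|\geq\frac{r+1}{n+1}\eps d^{n-1}$. We start with $D\times\p^n$. To pass from $r$ to $r-1$, it is enough to find a bihomogeneous form of degree $d^{O(1)}$ that is nonzero on $\TT$ and vanishes on at least a proportion
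\begin{equation}\label{eq:prop}
d^{-O(1)}q^{-\eps d^{n-1}/(2n+2)}
\end{equation}
of these graphs. By B\'ezout's theorem, one component of its zero set on $\TT$ will then do. The construction cannot reach $r=0$, because the graphs are distinct. We show that at each stage we find either such a form or the curve $C$.

\emph{Choice of a residue class.} No $g(D)$ lies in the base locus of $A$, so some $s_0\in A$ is nonzero on $\TT$. By the Jacobian criterion, there is a multiple $J$ of $s_0$, of degree $d^{O(1)}$, that vanishes on the singular locus of $\TT$ but not on $\TT$. We may assume that $J$ is nonzero on half of the graphs, and we keep only those.

Fix a small $\eta\in(0,1)$. There are exponentially many irreducible forms $\varphi\in\kk[x_0,x_1]$ of degree $\lceil\eta d\rceil$, and their divisors on $D$ have pairwise no common component. For each $g$, only $d^{O(1)}$ of these divisors share a component with that of $J(x,g(x))|_D$. So we can choose $\varphi$ such that this does not happen for half of the remaining $g$.

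Sort these $g$ by their degree and by their coordinates modulo $\varphi$ and the equation of $D$. The quotient of $S_j$ by these two forms has dimension at most $\deg(D)\deg(\varphi)h'(j)$. Hence, if $\eta=\eta(\eps,a)$ is small enough, some class $G'$ has at least the proportion \eqref{eq:prop}.

Let $y$ be a generic point of $D\cap\{\varphi=0\}$. Above $y$, all graphs of $G'$ pass through the same smooth point $z$ of $\TT$. They are local sections of $\TT\to D$, so this morphism is smooth at $z$. Thus
\[
\widehat\OO_{\TT,z}=\widehat\OO_{D,y}[[t_1,\dots,t_r]],
\]
where we can choose the $t_i$ to be divisible by $\varphi$ on every graph of $G'$.

\emph{The determinant.} The generic fiber $T\subset\p^n_{\kk(D)}$ of $\TT$ has a smooth rational point, so it is geometrically integral. The system $A$ maps it birationally onto a variety of some degree $\delta\leq d^{O(1)}$. Choose $s_1,\dots,s_M\in A^\delta$ that restrict to a basis of $A^\delta|_T$ over $\kk(D)$. Then $M\leq d^{O(1)}$. Projecting onto a hypersurface of degree $\delta$ shows that $M\geq\delta^{r+1}/(r+1)!$.

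Let $s_i^g$ be $s_i\circ g$ divided by the $\delta$-th power of the greatest common divisor of $A\circ g$. It is a form of degree at most $\delta awd$. For $g_1,\dots,g_M\in G'$, consider $\Delta=\det(s_i^{g_j})|_D$. If all these determinants vanish, Cramer's rule gives a combination $\sum c_i(x)s_i$ of degree $d^{O(1)}$ that vanishes on all graphs of $G'$ but not on $\TT$. This is the required form.

Otherwise, take $\Delta\neq0$. At each $y$, expand the functions $s_i/s_0^\delta$ as power series in $t$, and expand $\Delta$ multilinearly. Only the terms that involve $M$ distinct monomials survive. At least half of these monomials have degree at least $(M/2)^{1/r}-1$. So $\Delta$ is divisible on $D$ by $\varphi^\sigma$, with $\sigma\geq\frac M2((M/2)^{1/r}-1)$. Comparing degrees gives $\sigma\eta d\leq M\delta awd$, and therefore
\[
\delta\leq2(r+1)!\,(3aw/\eta)^r .
\]

By Lemma~\ref{lem:rigid}, the hypersurfaces $g(D)$ with $g\in G$ are not all equal, so $\TT$ dominates $\p^n$. Hence a component $C$ of the intersection of $T$ with $r-1$ generic hyperplanes is a covering curve. Since $[A]-w[S_1]$ is nef, we have $w^{r-1}A\cdot C\leq\delta$, as needed.
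\end{proof}

\section{Fibrations into curves}\label{sec:fib}

By a \emph{fibration} we mean a dominant map $\pi\colon\p^n\dashrightarrow Z$ over $\kk$ such that $\dim Z=n-1$ and $E=\kk(Z)$ is algebraically closed in $K$. We identify fibrations that have the same field $E$. A \emph{fiber} is a covering curve $F$ on which all elements of $E$ are constant. Any two fibers are conjugate under $\Aut(\Omega/\kk)$, so $V\cdot F$ does not depend on the choice of $F$.

The set $\Sigma(F)$ is finite. Indeed, a point of $F$ where $\pi$ is defined maps to a generic point of $Z$, so it lies in no $\kk$-subvariety of codimension $2$. We put
\[
\Bir_d(\pi,m)=\{f\in\Bir_d\mid V_f\cdot F\leq m\}.
\]
Note that $V_f\cdot F=\deg f(F)$.

\begin{proposition}\label{prop:fib}
For every $\eps>0$ there are fibrations $\pi_1,\dots,\pi_s$ and an integer $m$ such that, for large $d$, all but $q^{5\eps d^{n-1}}$ elements of $\Bir_d$ lie in $\bigcup_i\Bir_d(\pi_i,m)$.
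\end{proposition}

\begin{proof}
Assume the contrary. There are only countably many fibrations. So along an infinite sequence of degrees, there are sets $B_d\subset\Bir_d$ with $\|B_d\|\geq5\eps d^{n-1}$ such that, for each $(\pi,m)$, the set $B_d$ is disjoint from $\Bir_d(\pi,m)$ for large $d$. Write $\Lambda_e(f)=(V_f)_{[e]}$.

\emph{Step 1: passing to a limit.} Replace $B_d$ by its largest intersection with one of the sets of Proposition~\ref{prop:balls}. To $f\in B_d$ associate $g=f^{-1}\circ f_0$. Then $\deg g\leq Ld$ and $V_f\cdot\ell_g\leq d$. By Lemma~\ref{lem:roots}(3), there is $a$, independent of $d$, such that
\begin{equation}\label{eq:low}
S_1\cdot\ell_g\leq ad/3\quad\text{and}\quad\Lambda_e(f)\cdot\ell_g\leq ad/3\quad\text{for all }e\leq d.
\end{equation}
Let $c=c(\eps,a)$ be given by Proposition~\ref{prop:det}.

There are finitely many linear systems of each degree. By a diagonal argument, we can pass to a subsequence and shrink the $B_d$, keeping $\|B_d\|\geq3\eps d^{n-1}$, so that the following holds. For each $j\geq1$ there is a system $\Lambda^{(j)}$ such that $\Lambda_{8^j}(f)=\Lambda^{(j)}$ for all $f\in B_d$ when $d$ is large. Put $A_j=S_1\Lambda^{(j)}$.

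\emph{Step 2: we have $[A_j]^n\geq\eps_18^{j(n-1)}$, with $\eps_1>0$ independent of $j$.} Take $d$ large, and let $V$ be the sum of the $V_f$ with $f\in B_d$. By Lemma~\ref{lem:rigid}, $(n+1)\dim V|_D\geq3\eps d^{n-1}$. So $V|_D$ defines a generically finite map, by Lemma~\ref{lem:sweep}(2) with $b=0$. It follows that
\[
\deg(D)\,[V]^{n-1}[S_1]\geq\dim V|_D-n .
\]
By Lemma~\ref{lem:roots}(1), the class $d8^{-j}[\Lambda^{(j)}]-[V]$ is effective. Hence
\[
[A_j]^n\geq[\Lambda^{(j)}]^{n-1}[S_1]\geq(8^j/d)^{n-1}[V]^{n-1}[S_1],
\]
which gives the claim.

\emph{Step 3: a family of curves.} For $i\geq1$, apply Proposition~\ref{prop:det} with $w=2^i$ and $V=\prod_{j\leq i}(\Lambda^{(j)})^{2^{i-j}}$. Its hypothesis holds by \eqref{eq:low}. We get a covering curve $C$ with
\begin{equation}\label{eq:curve}
\deg C\leq c\quad\text{and}\quad A_j\cdot C\leq c2^j
\end{equation}
for all $j\leq i$. Covering curves of degree at most $c$ form a Noetherian subspace of the Hilbert scheme, and the conditions \eqref{eq:curve} are closed in it. So some covering curve satisfies them for all $j$.

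Cut the closure of this point of the Hilbert scheme by general hypersurfaces. We obtain an integral $\bk$-variety $Y$ of dimension $n-1$ whose generic member is covering and satisfies \eqref{eq:curve} for all $j$. The universal curve over $Y$ is generically finite over $\p^n$.

Let $u_1,\dots,u_{n-1}$ be a transcendence basis of $\bk(Y)$. Let $P_i(x,T)$ be the irreducible polynomial over $\bk$, homogeneous in $x$, with $P_i(x,u_i)=0$ on the universal curve. View each $P_i$ as a polynomial in $T$, and let $E_0\subset\bk K$ be generated over $\bk$ by the ratios of its coefficients, for all $i$. The $u_i$ are algebraic over $E_0$, so $E_0$ has transcendence degree at least $n-1$.

\emph{Step 4: if $j$ is large, then $E_0$ is constant on every covering curve $C$ with $A_j\cdot C\leq c2^j$.} Put $e=8^j$. For transcendental $\lambda$, let $X_\lambda$ be the reduced hypersurface $P_i(x,\lambda)=0$. Its components are swept out by generic members of $Y$ with $u_i=\lambda$. For $l\to\infty$, Lemma~\ref{lem:sweep}(2) and Step~2 give
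\[
\dim A_j^l|_{X_\lambda}=O(2^jl^{n-1}e^{n-2})\quad\text{and}\quad\dim A_j^l\geq\frac{\eps_1}{2\,n!}\,l^ne^{n-1},
\]
with an implied constant independent of $j$. So a nonzero element $s$ of $A_j^l$, with coefficients algebraic over $\kk(\lambda_1,\dots,\lambda_M)$, vanishes on $X_{\lambda_1},\dots,X_{\lambda_M}$. Here $M\geq\eps_2l4^j$, with $\eps_2>0$ independent of $j$.

Take the $\lambda$'s algebraically independent over a field of definition of $C$. Then $s|_C\neq0$. Suppose that a ratio of coefficients of $P_i$ is not constant on $C$. Then each $X_\lambda$ contains a generic point of $C$, and these $M$ points are distinct. This gives $\eps_2l4^j\leq lc2^j$, which is false for large $j$.

Fix $j$ as in Step~4. For every curve $C$ as there, the field of functions that are constant on $C$ is the algebraic closure of $E_0$ in $\bk K$, and it has transcendence degree $n-1$. This class of curves is stable under $\Aut(\Omega/\kk)$, so the field descends to $\kk$. We obtain a fibration $\pi$ such that \emph{every covering curve with $A_j\cdot C\leq c2^j$ is a fiber $F$ of $\pi$}. By Step~3, $\deg F\leq c$.

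\emph{Step 5: bounding $V_f\cdot F$.} Choose $\delta\in(0,1)$ such that $(2c+1)^2h(e)\leq\eps d^{n-1}/2$ for all $e\leq\delta d$ when $d$ is large. For such $e$, we claim that
\[
B_d^e=\{f\in B_d\mid c<\Lambda_e(f)\cdot F\leq2c\}\quad\text{satisfies}\quad\|B_d^e\|<2\eps d^{n-1}.
\]
For $f\in B_d^e$, choose a subsystem $\Lambda'\subset\Lambda_e(f)$ of dimension at most $2c+1$ that has the same restriction to $F$. There are $d^{O(1)}$ possible hulls of $\Lambda_e(f)$ along $F$. Each has dimension at most $(2c+1)h(e)$, by Lemma~\ref{lem:sweep}(1). So if the claim fails, $q^{\eps d^{n-1}}$ maps share the same $\Lambda'$. By \eqref{eq:low}, Proposition~\ref{prop:det} applies with $w=1$ and $V=\Lambda^{(j)}\Lambda'$. It gives a covering curve with $A_j\cdot C+\Lambda'\cdot C\leq c$. This curve is a fiber, contradicting $\Lambda'\cdot F>c$.

Hence some $f\in B_d$ lies in no $B_d^e$. We have $\Lambda_1(f)\cdot F\leq\deg F\leq c$. By Lemma~\ref{lem:roots}(2) and induction, $\Lambda_e(f)\cdot F\leq c$ for all powers of two $e\leq\delta d$. Lemma~\ref{lem:roots}(1) now gives $V_f\cdot F\leq2c/\delta$. This contradicts the choice of $B_d$.
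\end{proof}

\section{Groups fixing a fibration}\label{sec:groups}

In this section we fix an integer $m$ and a fibration $\pi$, with field $E$ and fiber $F$. Constants may depend on them. A \emph{coset} means a set $f_0\circ\Bir(\p^n/\pi)$.

\subsection{The number of cosets}

\begin{lemma}\label{lem:cosets}
The set $\Bir_d(\pi,m)$ meets $q^{O(d^{n-2}\log d)}$ cosets.
\end{lemma}

\begin{proof}
The coset of $f$ is determined by the functions $u\circ f^{-1}$, where $u$ runs through a finite set of generators of $E$. As $E$ is algebraically closed in $K$, we may assume that $u=u_1/u_0$ is not a $p$-th power in $K$. The generic member of the pencil $X_\lambda=\{u_1=\lambda u_0\}$ is then reduced, and it is swept out by fibers.

Fix the hull $V$ of $V_f$ along $F$, for which there are $d^{O(1)}$ choices. By Lemma~\ref{lem:sweep}(2), the image of $V$ modulo $u_1-\lambda u_0$ has dimension $O(d^{n-2})$ for generic $\lambda$. By semicontinuity, the same bound holds for all $\lambda$.

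The maps $f$ and $f^{-1}$ contract $d^{O(1)}$ hypersurfaces. So an extension of $\kk$ of degree $O(\log d)$ contains three values $\lambda$ for which no component of $X_\lambda$ or of $\{u\circ f^{-1}=\lambda\}$ is contracted. For these values, the second divisor is determined by the coordinates of $f$ modulo $u_1-\lambda u_0$. This leaves $q^{O(d^{n-2}\log d)}$ possibilities for the three values and divisors, and they determine $u\circ f^{-1}$.
\end{proof}

We call $\pi$ \emph{rational} if $K/E$ is separable and $\widetilde F\simeq\p^1$. In this case $K/E$ is a regular extension, that is, the generic fiber is geometrically integral.

\begin{lemma}\label{lem:irrational}
If $\pi$ is not rational, each coset contains $d^{O(1)}$ elements of $\Bir_d$.
\end{lemma}

\begin{proof}
We may assume that $\Aut(K/E)$ is infinite. Its fixed field is then $E$. A field is separable over the fixed field of any group of automorphisms \cite[\S15]{Bou}, so $K/E$ is separable. Hence $\widetilde F$ has genus $1$.

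Choose a finite extension $E'/E$ over which $\widetilde F$ is an elliptic curve, with function field $K'=KE'$. An element $\gamma\in\Bir(\p^n/\pi)$ is determined by the image of the tautological point of $\widetilde F(K')$. This image has height $\deg\gamma$ in $\p^n(K)$. The group $\widetilde F(K')$ is finitely generated, and the N\'eron--Tate height is positive definite modulo torsion, since $\kk$ is finite \cite[Chapters~5 and~6]{Lang}. So there are $d^{O(1)}$ elements $\gamma$ of degree at most $d^n$.
\end{proof}

\subsection{Rational fibrations}

\begin{lemma}\label{lem:split}
Let $\pi$ be rational. Let $V\subset S_d$ have no fixed component, and assume $V\cdot F\leq m$. There are a linear system $U$ of degree $d+O(1)$ with $U\cdot F=0$, a form $b_0$, and $E$-linearly independent $b_1,\dots,b_r\in K$, such that $b_0V\subset Ub_1+\dots+Ub_r$.
\end{lemma}

\begin{proof}
Let $\mathcal C$ be the regular projective curve over $E$ with function field $K$. Let $\Delta_V$ be the smallest divisor on it with $V/x_0^d\subset H^0(\Delta_V)$. It has degree $V\cdot F$, and it is supported on a finite set independent of $V$.

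Every divisor of degree zero on $\mathcal C$ becomes principal on $\widetilde F$. Taking a norm shows that it is torsion. So there are a divisor $\Delta$ in a fixed finite list and $w\in K^*$ with $\Delta_V=\Delta-\operatorname{div}w$. Fix a basis $b_1,\dots,b_r$ of $H^0(\Delta)$ for each $\Delta$ in the list. Write $s\in V$ as
\[
s=x_0^dw\sum u_i(s)b_i,\qquad u_i(s)\in E.
\]
It is enough to show that the poles on $\p^n$ of the $x_0^dw\,u_i(s)$ are bounded by a fixed divisor $\{b_0=0\}$. We can then let $U$ be the span of the forms $b_0x_0^dw\,u_i(s)$.

Let $P$ be a prime divisor of $\p^n$. If $P$ dominates $Z$, then $x_0^dw$ has the same order along $P$ as $\Delta$, and nonzero elements of $E$ have order zero. For the other $P$, it suffices to prove that
\[
\ord_P\Big(\sum u_ib_i\Big)\leq\min_i\ord_Pu_i+c_P\qquad\text{for all }u_i\in E,
\]
with constants $c_P$ that vanish for almost all $P$.

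After shrinking the source and the base, $\pi$ is smooth with geometrically integral fibers, and on each fiber the $b_i$ are regular and linearly independent. This gives $c_P=0$ for almost all $P$.

For each remaining $P$, let $\widehat E\subset\widehat K$ be the completions at $P$. The ring $K\otimes_E\widehat E$ is a localization of the ring of an integral affine curve over $\widehat E$. If its map to $\widehat K$ had a kernel, then $K$ would lie in a finite extension of $\widehat E$. This is impossible: the residue field of $\widehat E$ has transcendence degree at most $n-2$, while that of $P$ has transcendence degree $n-1$. So the $b_i$ are independent over $\widehat E$. The constant $c_P$ exists because all norms on $\widehat E^r$ are equivalent.
\end{proof}

The \emph{star} with center $o\in\p^n(\kk)$ is the fibration by lines through $o$.

\begin{lemma}\label{lem:nonstar}
If $\pi$ is rational and not a star, there is $\theta>0$ such that, for large $d$, each coset contains at most $q^{(4-\theta)h(d)}$ elements of $\Bir_d(\pi,m)$.
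\end{lemma}

\begin{proof}
Fix one of the $d^{O(1)}$ hulls $V$ of $V_f$ along $F$, and keep the notation of Lemma~\ref{lem:split} and its proof. The coordinates of $f$, divided by $x_0^dw$, restrict on $\widetilde F$ to a tuple of binary forms of degree at most $m$ without common zero. When $f$ varies in a coset, these tuples lie in a single $\GL_2$-orbit. Its closure has dimension at most $4$ and bounded degree.

Since $K/E$ is regular, the $b_i$ remain independent on $\widetilde F$. So the vectors $(u_i(f_j))_{i,j}$ lie on an affine variety of dimension at most $4$ and bounded degree. Their entries lie in a set with $q^{\dim U}$ elements. Slicing by coordinate hyperplanes shows that there are $O(q^{4\dim U})$ such vectors. It remains to bound $\dim U$. Let $H$ be a generic hyperplane.

Assume that $\deg F\geq2$. Then $H$ contains two independent generic points of $F$, and some $x_i/x_j$ separates them. Let $s,s'\in U\otimes\kk(H)$, where $\kk(H)$ is the field of definition of $H$. These forms are proportional on $F$. So if $x_is+x_js'$ vanishes on $H$, both vanish on $F$, and hence are zero. Thus $2\dim U\leq h(d+O(1))$.

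Assume that $F$ is a line. It contains no $\bk$-point, as otherwise $\pi$ would be a star. Since $U\cdot F=0$, some $P\in\Sigma(F)$ has $\ord_PU\geq d/\#\Sigma(F)$. The valuation $\ord_P$ of $\bk K$ is divisorial, and its center on $\p^n$ has positive dimension. By Izumi's theorem \cite{Rees}, it is bounded by a constant times the multiplicity along its center. So $U|_H$ has a base point of multiplicity at least $\eta d$, for a constant $\eta>0$. As $U$ restricts injectively to $H$, we get $\dim U\leq(1-\eta^{n-1}+o(1))h(d)$.
\end{proof}

\begin{lemma}\label{lem:star}
If $\pi$ is a star and $m\geq2$, each coset contains at most $q^{(2+o(1))h(d)}$ maps $f\in\Bir_d$ with $V_f\cdot F=m$.
\end{lemma}

\begin{proof}
Take $o=[1:0:\dots:0]$ and $R=\bk[x_1,\dots,x_n]$, so that $m$ is the degree of $f$ in $x_0$. If $n\geq3$, choose a representative $f_0$ of the coset that has degree $d$. If $n=2$, the coset is determined by the function $(x_1/x_2)\circ f^{-1}$, which has degree $m$. So there are finitely many cosets, and we choose their representatives $f_0$ independently of $d$.

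Write the $i$-th coordinate of $f_0$ as $\Phi_i(x_0,1)$, where $\Phi_i\in R[X,Y]$ is a binary form of degree $m$. The $\Phi_i$ have no common zero over the algebraic closure of the fraction field of $R$. So their ideal contains $\varrho X^{2m}$ and $\varrho Y^{2m}$, for some nonzero $\varrho\in R$ of degree $O(\deg f_0)$.

We have $f=f_0\circ\gamma$, where $\gamma=(\alpha,\beta,\alpha',\beta')$ is as in \eqref{eq:jonq} and has degree $d^{O(1)}$. Then
\[
\Phi(\gamma):=\Phi(\alpha x_0+\beta,\alpha'x_0+\beta')=\psi f
\]
for a form $\psi\in R$ all of whose prime factors divide $\varrho$.

For each prime factor $P$ of $\varrho$, extend $\ord_P$ to a splitting field of the nonzero $\Phi_i$, and then to polynomials in $x_0$ by the Gauss norm. Factor each nonzero $\Phi_i$ into a scalar and linear forms $l_{ij}(X,Y)$ of order zero. The numbers $\ord_Pl_{ij}(\gamma)$ have bounded denominators and lie between $0$ and $d^{O(1)}$. So we can fix all of them, as well as $\deg\gamma$, at the cost of a factor $q^{O(\deg f_0\log d)}=q^{o(h(d))}$. This fixes $\psi$ up to a scalar.

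The quadruples $\gamma'$ of forms in $R$ of the given degrees, for which all these orders are at least the fixed values, form a vector space $\mathcal L$. For nonzero $\gamma'\in\mathcal L$, the quotient $\Phi(\gamma')/\psi$ is a nonzero tuple of forms of degree $d$. So the four entries of $\gamma'$ cannot all vanish to order greater than $d/m$ at a point of $\p^{n-1}$ where $\psi\neq0$. Hence $\dim\mathcal L\leq4h(\lfloor d/m\rfloor)\leq(2+o(1))h(d)$.
\end{proof}

\section{Counting Cremona transformations}\label{sec:count}

\subsection{Maps sending a star to lines}

Let $\pi$ be a star. If $n=2$, every element of $\Bir_d(\pi,1)$ sends $\pi$ to a pencil of lines, so it is a de Jonqui\`eres map. In higher dimension this is true up to a small error.

\begin{lemma}\label{lem:monoid}
Let $n\geq3$ and let $\pi$ be a star. At most $q^{N(d)-(2-o(1))h'(d)}$ elements of $\Bir_d(\pi,1)$ are not de Jonqui\`eres maps.
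\end{lemma}

\begin{proof}
Take $o=[1:0:\dots:0]$. Then $f=x_0\mathbf a+\mathbf b$, where $\mathbf a$ and $\mathbf b$ are tuples of forms in $x_1,\dots,x_n$ of degrees $d-1$ and $d$. They span a saturated subsheaf $\mathcal S\subset\OO_{\p^{n-1}}^{n+1}$ of rank $2$, which records the image of each line through $o$. It depends only on the coset of $f$. Let $\kappa\geq1$ be the degree of its coprime Pl\"ucker coordinates.

If $\kappa=1$, these coordinates embed $\p^{n-1}$ linearly in the Grassmannian. The lines in a linear subspace of the Grassmannian either lie in a plane or share a point. Our lines cover $\p^n$, so they share a point, and $f$ is a de Jonqui\`eres map.

In general, $\mathcal S$ restricts to $\OO(-\kappa_1)\oplus\OO(-\kappa_2)$ on a generic line, with $\kappa_i\geq0$ and $\kappa_1+\kappa_2=\kappa$. Restricting successively to generic hyperplanes gives $h^0(\mathcal S(j))\leq h(j-\kappa_1)+h(j-\kappa_2)$. Put $\kappa'=\min(\kappa,\lceil\log^2d\rceil)$. For $1\leq j=o(d)$ we have $h(d)-h(d-j)\sim jh'(d)$. So for $\kappa\geq2$,
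\[
h^0(\mathcal S(d-1))+h^0(\mathcal S(d))\leq N(d)-(2\kappa'-2)(1-o(1))h'(d).
\]
This bounds the number of $f$ with a given $\mathcal S$. There are $q^{(\log d)^{O(1)}}$ sheaves with $\kappa\leq\lceil\log^2d\rceil$. By Lemma~\ref{lem:cosets}, only $q^{O(h'(d)\log d)}$ sheaves occur in all. Both ranges of $\kappa$ therefore satisfy the stated bound.
\end{proof}

\begin{lemma}\label{lem:jonq}
The number of de Jonqui\`eres maps of degree $d$ satisfies the formula of Theorem~\ref{thm:count}, with the stated error.
\end{lemma}

\begin{proof}
There are $\#\p^n(\kk)^2\cdot\#\PGL_n(\kk)$ choices of two stars and a linear isomorphism between their bases. For each choice, the maps of degree $d$ inducing it correspond to the quadruples in \eqref{eq:jonq}, up to $\kk^*$. A map arises from two choices only if $V_f$ has two points of multiplicity $d-1$, and there are $q^{O(d^{n-2})}$ such maps.

Among the $q^{N(d)}$ quadruples, $O(q^{3h(d)})$ satisfy $\alpha\beta'=\alpha'\beta$. If $n=2$, then $N(d)=4d$, and M\"obius inversion on $\p^1$ shows that the proportion of coprime quadruples is $\rho_2$ for $d\geq3$. If $n\geq3$, at most $q^{h(j)+N(d-j)}$ quadruples have a common factor of degree $j$. This exponent is convex for $1\leq j\leq d$. Its values at $j=1$ and $j=d$ are at most $N(d)-(4-o(1))h'(d)$, which gives the claim.
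\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:structure}]
Apply Proposition~\ref{prop:fib} with $\eps/6$, and then Lemma~\ref{lem:cosets}. By Lemma~\ref{lem:irrational}, the fibrations that are not rational account for $q^{O(d^{n-2}\log d)}$ maps, so they can be discarded.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:count}]
By Proposition~\ref{prop:fib}, all but $q^{h(d)}$ elements of $\Bir_d$ lie in finitely many sets $\Bir_d(\pi_i,m)$, where the $\pi_i$ and $m$ do not depend on $d$. These sets meet $q^{o(h(d))}$ cosets, by Lemma~\ref{lem:cosets}. Lemmas~\ref{lem:irrational}, \ref{lem:nonstar} and~\ref{lem:star} then give $\theta'>0$ such that all but $q^{(4-\theta')h(d)}$ elements of $\Bir_d$ lie in $\Bir_d(\pi,1)$ for some star $\pi$. Since $N(d)\sim4h(d)$ and $h'(d)\sim d^{n-2}/(n-2)!$, the theorem follows from Lemmas~\ref{lem:monoid} and~\ref{lem:jonq}.
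\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:inv}]
A de Jonqui\`eres map is the product of a linear map and an element of $\Bir(\p^n/\pi)\simeq\PGL_2(E)$, for a star $\pi$. A nontrivial element of $\PGL_2(E)$ is conjugate to some $z\mapsto-b/(z+a)$. This is the composition of $z\mapsto-z-a$ and $z\mapsto b/z$, both of order at most $2$.
\end{proof}

\end{document}
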